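\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\RR}{\mathbb R}

\begin{document}

\title{Shub's growth rate inequality holds for $C^\infty$ branched coverings of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Shub asked whether the number of periodic points of a smooth map of the two-sphere of degree $d$ grows at exponential rate at least $\log|d|$. We answer positively for all $C^\infty$ branched coverings, and more generally whenever the growth rate of area is less than $2\log|d|$. The main estimate holds for every $C^\infty$ map $f$ of the sphere: $f^n$ has at least $|1+d^n|-e^{n(\htop(f)/2+o(1))}$ fixed points.
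\end{abstract}

\tableofcontents

\section{Introduction}

The Lefschetz formula counts fixed points with their indices. Let $S\subset\RR^3$ be the unit sphere and let $f:S\to S$ have degree $d$. If $\Fix(f^n)$ is finite, then
$$\sum_{x\in\Fix(f^n)}\ind(f^n,x)=1+d^n.$$
A few points may carry the whole sum. For example, the continuous map $z\mapsto 2z^2/|z|$ has degree two and only two periodic points. Shub and Sullivan \cite{SS74} proved that for a $C^1$ map, the indices of a given isolated periodic point stay bounded under iteration. Hence a $C^1$ map with $|d|\ge2$ has infinitely many periodic points. Put
$$p(f)=\limsup_{n\to\infty}\frac1n\log\#\Fix(f^n)\in[0,+\infty].$$
The problem raised in \cite{SS74}, and restated for the sphere by Shub \cite{Shu06}, is whether smoothness implies the \emph{growth rate inequality}
\begin{equation}\label{e.shub}
p(f)\ge\log|d|.
\end{equation}
The difficulty is that the bound of Shub and Sullivan is not uniform in the periodic point. A new orbit of period $n$ may have an index of size $|d|^n$.

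Our first theorem settles the problem for $C^\infty$ branched coverings.

\begin{theoremalph}\label{Thm:branched}
Let $f:S\to S$ be a $C^\infty$ map of degree $d$ with $|d|\ge2$. If $f$ is a branched covering, or if the Jacobian of $f$ does not change sign, then $p(f)\ge\log|d|$.
\end{theoremalph}

To our knowledge, apart from the case where the periodic points are nondegenerate, \eqref{e.shub} was known only in the presence of additional structure. Pugh--Shub \cite{PS14} and Misiurewicz \cite{Mis14} treated maps that preserve the foliation by latitudes, and Graff--Misiurewicz--Nowak-Przygodzki \cite{GMN16} treated such maps in higher dimension. Iglesias--Portela--Rovella--Xavier \cite{IPRX20} treated branched coverings with a suitable completely invariant region. These works need at most $C^1$ regularity. We need $C^\infty$ regularity, but no invariant foliation or region.

Theorem~\ref{Thm:branched} has a version for maps with folds. Define the growth rate of area by
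$$v(f)=\limsup_{n\to\infty}\frac1n\log\int_S|\Jac f^n|.$$
One always has $v(f)\ge\log|d|$.

\begin{theoremalph}\label{Thm:area}
Let $f:S\to S$ be a $C^\infty$ map of degree $d$ with $|d|\ge2$. If $v(f)<2\log|d|$, then $p(f)\ge\log|d|$.
\end{theoremalph}

The hypothesis holds if every point has fewer than $d^2$ preimages, or if $\sup|\Jac f|<d^2$. In both cases of Theorem~\ref{Thm:branched} one has $\int|\Jac f^n|=4\pi|d|^n$. So Theorem~\ref{Thm:branched} follows from Theorem~\ref{Thm:area}.

Recall that $\htop(f)\ge\log|d|$ by Misiurewicz--Przytycki \cite{MP77}. This does not give \eqref{e.shub} through Katok's horseshoes \cite{Kat80}, because all measures of large entropy may have a zero Lyapunov exponent. The next theorem requires no hyperbolicity.

\begin{theoremalph}\label{Thm:half}
Let $f:S\to S$ be any $C^\infty$ map, and let $d$ be its degree. For every $\varepsilon>0$ and all large $n$,
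$$\#\Fix(f^n)\ge|1+d^n|-\exp\Big(n\Big(\frac{\htop(f)}2+\varepsilon\Big)\Big).$$
In particular, if $\htop(f)<2\log|d|$, then $\liminf_{n\to\infty}|d|^{-n}\#\Fix(f^n)\ge1$.
\end{theoremalph}

The constant $1$ is attained by $z\mapsto z^d$.

We do not prove \eqref{e.shub} for every $C^\infty$ map, and we say nothing about finite regularity. Our proofs show that a $C^\infty$ counterexample would satisfy $2\log|d|\le\htop(f)\le v(f)$, and that each of its ergodic measures with entropy greater than $p(f)$ would have a zero exponent. This case remains open.

The main tool comes from the work of Luo and Yang \cite{LuY24} on long unstable manifolds, which builds on the reparametrizations of Yomdin \cite{Yom87} and Burguet \cite{Bur12}. They follow a parametrized piece under a fixed iterate of the map and distinguish two kinds of times. At the times when the piece may be long, they pay a crude price. At the other times, reparametrization costs almost nothing. Thus a piece that does not become long produces no entropy.

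We apply this principle to two-dimensional pieces along periodic orbits. A fixed point of $f^n$ can have a large index only if $Df^n$ is the identity there. The derivative along such an orbit is periodic, and we show that it is dominated by its values at just two times. These times cut the orbit into two arcs. We pay the full entropy on the shorter arc, whose length is at most $n/2$. After that, the pieces cannot become long on the other arc. This gives the factor $1/2$ in Theorem~\ref{Thm:half}. A second ingredient bounds the total index of the degenerate points by an area, which reparametrizations can estimate.

Yomdin theory was used earlier by Burguet \cite{Bur20} to count periodic points of surface diffeomorphisms whose exponents are bounded away from zero. Here both exponents of the relevant orbits vanish.

\section{The fixed point index}\label{Sec:index}

Let $T:S\to S$ be smooth with finitely many fixed points. If $T(x)=x$ and $D_xT\neq{\rm Id}$, then
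\begin{equation}\label{e.rank-one}
|\ind(T,x)|\le1.
\end{equation}
Indeed, in suitable coordinates in the source and the target, $T-{\rm id}$ has the form $(s,t)\mapsto(s,\phi(s,t))$. Up to sign, its local degree is that of the function $t\mapsto\phi(0,t)$.

To deal with the other fixed points, take $\eta\in(0,1]$ and set
$$w=\frac{T-{\rm id}}\eta:S\to\RR^3,\qquad \rho=\|Dw\|_{\rm HS}^2,$$
where $\|\cdot\|_{\rm HS}$ is the Hilbert--Schmidt norm. Let $A$ be an upper bound for the first and second derivatives of $w$ and $\rho$. Define
\begin{equation}\label{e.EH}
\tau=A^{-20},\qquad E=\{|w|\le2\tau,\ \rho\le2\},\qquad H=(w/\tau,\rho):S\to\RR^4.
\end{equation}
For $E'\subset E$, let $|H|_{E'}=\int_{E'}\|\wedge^2DH\|$ be the area of $H(E')$ counted with multiplicity. In this section, $C$ denotes absolute constants and $A$ is larger than a suitable absolute constant.

\begin{Proposition}\label{Pro:index}
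One has $|1+\deg T|\le\#\Fix(T)+C(1+|H|_E)$.
\end{Proposition}

We first need an elementary estimate of near-critical values, in the spirit of \cite{Yom83}. Put $\kappa=A^{-4}$ and
$$B=\{|w|\le2\tau,\ 1\le\rho\le2,\ |dw\wedge d\rho|\le\kappa\}.$$

\begin{Lemma}\label{Lem:sard}
The Lebesgue measure of $\rho(B)$ is at most $C/A$.
\end{Lemma}

\begin{proof}
Since $\rho\ge1$ on $B$, this set is the union of the three sets $B_i=B\cap\{|\nabla w_i|\ge1/2\}$. Fix $i$ and work in a fixed finite atlas. Cover $S$ by $CA^2$ squares of side at most $1/A$, so small that the oscillation of $dw_i$ on each is much less than $|dw_i|$ at the points of $B_i$.

Consider a square that meets $B_i$. Use linear coordinates $(s,t)$ in which $dw_i$ is proportional to $dt$ at one point of $B_i$. By the mean value theorem, any two points of $B_i$ in the square satisfy $|t-t'|\le C(|s-s'|+\tau)$. So the part of $B_i$ in the square is covered by $C/(A\kappa)$ balls of radius $\kappa$.

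Let $x,x'\in B_i$ lie in one such ball. Since $|dw_i\wedge d\rho|\le\kappa$ at $x$, we can write $d\rho(x)=\beta\,dw_i(x)+O(\kappa)$ with $|\beta|\le CA$. Taylor's formula gives
$$\rho(x')-\rho(x)=\beta\big(w_i(x')-w_i(x)+O(A\kappa^2)\big)+O(A\kappa^2)=O(A^2\kappa^2).$$
Hence $\rho(B_i)$ has measure at most $CA^2\cdot(A\kappa)^{-1}\cdot A^2\kappa^2=C/A$.
\end{proof}

Let $V(x)$ be the orthogonal projection of $w(x)$ to $T_xS$. From $|x+\eta w|=1$ we get
\begin{equation}\label{e.V}
V=w+\tfrac12\eta|w|^2x,\qquad\text{and}\qquad |V|\ge|w|/2\ \text{ on }E.
\end{equation}
The zeros of $V$ in $E$ are fixed points of $T$, and their indices as zeros of $V$ are their fixed point indices. Where $V\ne0$, let $\theta=\langle\nabla V,JV\rangle/|V|^2$, with $J$ the rotation by $\pi/2$. This $1$-form measures the rotation of $V$ relative to a parallel frame.

\begin{Lemma}\label{Lem:arcs}
Let $c\in[1,2]\setminus\rho(B\cup\Fix(T))$ and $a\in[\tau,2\tau]$. No component of $\Gamma=\{\rho=c,\ |w|\le a\}$ is a closed curve, and $|\int_\gamma\theta|\le2\pi$ for every component $\gamma$.
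\end{Lemma}

\begin{proof}
On $\Gamma$ we have $|dw\wedge d\rho|>\kappa$ and $\|Dw\|\le\sqrt2$. So $\kappa/2\le|\nabla\rho|\le A$, and $\Gamma$ lies in a smooth level curve whose geodesic curvature along $\Gamma$ is at most $2A/\kappa$. Parametrize a component $\gamma$ by arc length. Then
$$|w'|\ge\kappa/A=A^{-5},\qquad |w''|\le CA^5 .$$
On an interval of length $A^{-12}$, the vector $w'$ therefore changes by at most $CA^{-7}$, and $w$ moves by at least $A^{-17}/2>4\tau$. Thus $\gamma$ is shorter than $A^{-12}$. It is not closed, since $w'$ stays in a narrow cone.

By \eqref{e.V}, the covariant derivative of $V$ along $\gamma$ is $w'+O(\tau)$. In a parallel frame, $V$ is then a plane curve that avoids the origin and whose velocity stays in a narrow cone. It meets a suitable line through the origin at most once, so its argument changes by at most $2\pi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pro:index}]
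For $(a,c)\in[\tau,2\tau]\times[1,2]$, put
$$N(a,c)=\#\{|w|=a,\ \rho=c\},\qquad I(a)=\int_{\{|w|=a,\ \rho\le2\}}\Big(\frac{|w'|}\tau+\tau\Big)\,ds,$$
where $s$ is arc length. By the area formula for the map $(|w|/\tau,\rho)$, the mean value of $N$ is at most $C|H|_E$. By the coarea formula, the mean value of $I$ is at most
$$\frac1{\tau^2}\int_E\big|\,d|w|\wedge dw\big|+\int_E\big|\nabla|w|\big|\le C(1+|H|_E).$$
By Lemma~\ref{Lem:sard} and Sard's theorem, we can choose $(a,c)$ such that
\begin{itemize}
\item $a$, $c$ and $(a,c)$ are regular values of $|w|$, $\rho$ and $(|w|,\rho)$ respectively;
\item $c\notin\rho(B\cup\Fix(T))$;
\item $N(a,c)+I(a)\le C(1+|H|_E)$.
\end{itemize}
Then $R=\{|w|\le a,\ \rho\le c\}$ is a compact surface with corners, and $V$ does not vanish on its boundary. The form $d\theta$ is, up to sign, the area form of $S$. So Stokes' formula gives
$$2\pi\Big|\sum_{x\in R\cap\Fix(T)}\ind(T,x)\Big|\le4\pi+\Big|\int_{\partial R}\theta\Big|.$$
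On the part of $\partial R$ where $|w|=a$, \eqref{e.V} gives $|\theta|\le(2|w'|/\tau+4\tau)\,ds$. This part contributes at most $4I(a)$. The rest of $\partial R$ consists of $N(a,c)/2$ arcs, and each contributes at most $2\pi$ by Lemma~\ref{Lem:arcs}. Hence the total index in $R$ is at most $C(1+|H|_E)$ in absolute value.

A fixed point outside $R$ has $\rho>0$, so it satisfies \eqref{e.rank-one}. The Lefschetz formula concludes the proof.
\end{proof}

\section{The reparametrization lemmas}\label{Sec:rep}

For a $C^s$ map $h:[0,1]^2\to\RR^N$, write $\|h\|_s=\max_{1\le i\le s}\sup\|D^ih\|$. A \emph{reparametrization} is a $C^1$ map $\varphi:[0,1]^2\to[0,1]^2$ with $\|\varphi\|_1\le1$. To \emph{subdivide} a map means to precompose it with the $k^2$ homotheties of ratio $1/k$ whose images tile the square. This divides $\|\cdot\|_s$ by at least $k$.

We use the following lemma of Yomdin and Gromov \cite{Yom87,Gro87}. A detailed proof of the underlying algebraic lemma is in \cite{Bur08}.

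\begin{Lemma}\label{Lem:YG}
Given $s,N\ge1$, there is $C$ with the following property. Let $h:[0,1]^2\to\RR^N$ be $C^s$ with $\sup\|D^sh\|\le K$, where $K\ge1$. Then $\{|h|\le1\}$ is covered by the images of at most $CK^{2/s}$ reparametrizations $\varphi$ of class $C^s$ with $\|\varphi\|_s\le1$ and $\|h\circ\varphi\|_s\le1$.
\end{Lemma}

Given $r\ge2$, a $C^r$ map $\sigma:[0,1]^2\to S$ is called \emph{$\delta$-bounded} if $\|\sigma\|_r\le\delta$. We extend every map of $S$ to $\RR^3\setminus\{0\}$ by precomposing it with the radial projection. This does not change the norm of its first derivative on $S$.

The next lemma treats the two kinds of times. In the first, the position of the image is prescribed. In the second, the position is free but the image is not long.

\begin{Lemma}\label{Lem:step}
Given $r\ge2$, there is $C_r$ with the following property. For every smooth $g:S\to S$ there is $\delta_g\in(0,1]$ such that the following holds for $0<\delta\le\delta_g$. Let $\sigma_0$ and $\sigma$ be $\delta$-bounded, and let $Y$ be one of the sets
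$$\{t:\ |g\circ\sigma(t)-y|\le\delta\}\quad(y\in\RR^3),\qquad\qquad \{t:\ \|D_t(g\circ\sigma)\|\le\delta\}.$$
Then $Y$ is covered by the images of at most $C_rK^{4/(r-1)}$ reparametrizations $\varphi$ such that $\sigma_0\circ\varphi$ and $g\circ\sigma\circ\varphi$ are $\delta$-bounded. Here $K=\max\{1,\sup\|Dg\|\}$.
\end{Lemma}

\begin{proof}
In this proof, $C$ depends only on $r$. The chain rule gives $\|g\circ\sigma\|_r\le K\delta+O_{g,r}(\delta^2)$. Choose $\delta_g$ so that this is at most $2K\delta$.

For the first set, apply Lemma~\ref{Lem:YG} with $s=r$ to $(g\circ\sigma-y)/\delta$. We get $CK^{2/r}$ reparametrizations with $\|g\circ\sigma\circ\varphi\|_r\le\delta$ and $\|\sigma_0\circ\varphi\|_r\le C\delta$. A subdivision removes the constant.

For the second set, apply Lemma~\ref{Lem:YG} with $s=r-1$ to the matrix-valued map $h=D(g\circ\sigma)/(2\delta)$. We get $CK^{2/(r-1)}$ reparametrizations, and we keep those whose images meet $Y$. For these, $|h\circ\varphi|\le C$ on the whole square. Hence $\|g\circ\sigma\circ\varphi\|_1\le C\delta$. It follows that $g\circ\sigma(Y)$ is covered by $CK^{2/(r-1)}$ balls of radius $\delta$. Now apply the first case to each of these balls.
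\end{proof}

\section{Choose constants and sets}\label{Sec:const}

Fix a $C^\infty$ map $f:S\to S$ and $\varepsilon>0$.

\paragraph{Choose $L$.} By the chain rule, there is $L\ge1$ with the following property. For all $n\ge1$ and $0\le j\le n$, the derivatives of order at most $3$ of the extension of $f^j$ are bounded on $\{1/2\le|x|\le2\}$ by
$$\Lambda=\Lambda_n=e^{Ln}.$$

\paragraph{Choose $r$, $q$ and $\delta$.} Take $r$ such that
\begin{equation}\label{e.r}
1600L/(r-1)<\varepsilon.
\end{equation}
Then take $q$ such that $C_r\le e^{\varepsilon q/2}$. Put $g=f^q$ and $\delta=\delta_g$. With these choices, the number of reparametrizations in Lemma~\ref{Lem:step} is at most $e^{\varepsilon q}$.

\paragraph{Choose $E_n$.} For $T=f^n$, take
$$\eta=\Lambda^{-3},\qquad A=\Lambda^9$$
in Section~\ref{Sec:index}. The first two derivatives of $w$ and $\rho$ are $O(\Lambda^8)$, so this value of $A$ is admissible for large $n$. Let $E_n$ and $H_n$ be the set and the map defined by \eqref{e.EH}. For $x\in E_n$,
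\begin{equation}\label{e.En}
|f^n(x)-x|\le2\tau\eta,\qquad |D_xf^n(\xi)-\xi|\le\sqrt2\,\eta|\xi|\quad(\xi\in T_xS).
\end{equation}

From now on, $C$ may depend on $f$ and $\varepsilon$, but not on $n$. We write
$$B_n(x,\delta)=\{y\in S:\ |f^j(y)-f^j(x)|\le\delta\ \text{ for }0\le j\le n\}.$$
An \emph{$n$-chart} is a map $\sigma:[0,1]^2\to S$ such that $\sigma$ and $f^n\circ\sigma$ are both $1$-bounded.

\section{Cover the degenerate set}\label{Sec:cover}

The following theorem is proved in Section~\ref{Sec:proof-cover}.

\begin{Theorem}\label{Thm:cover}
For large $n$, the set $E_n$ is covered by the images of at most
$$Cn^2\exp\big(n(\htop(f)/2+4\varepsilon)\big)$$
$n$-charts.
\end{Theorem}

The map $H_n$ magnifies $f^n-{\rm id}$ and its derivative by an exponential factor. Nevertheless, each chart carries little area.

\begin{Proposition}\label{Pro:area}
For large $n$, if $\sigma$ is an $n$-chart with image $\sigma_*$, then $|H_n|_{E_n\cap\sigma_*}\le Cne^{\varepsilon n}$.
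\end{Proposition}

\begin{proof}
By the area formula, it suffices to bound the integral of $\|\wedge^2D(H_n\circ\sigma)\|$ over $\sigma^{-1}(E_n)$. Put
$$u=f^n\circ\sigma-\sigma,\qquad G=(D\sigma)^{\mathsf T}D\sigma,\qquad Q=\det G,\qquad P=\eta^{-2}\operatorname{tr}\big(\operatorname{adj}(G)\,(Du)^{\mathsf T}Du\big).$$
Then $0\le Q\le1$, $\|Q\|_{r-1}\le C$ and $\|P\|_{r-1}\le CA$. On the open set $\{Q>0\}$ we have
$$H_n\circ\sigma=\Big(\frac u{\eta\tau},\ \frac PQ\Big).$$

Since $\|DH_n\|\le CA/\tau=CA^{21}$, the integrand is at most $CA^{42}\sqrt Q$. So the set $\{Q\le A^{-84}\}$ contributes at most $C$. The rest of $\sigma^{-1}(E_n)$ is covered by the sets
$$Y_k=\sigma^{-1}(E_n)\cap\{e^{-k-1}<Q\le e^{-k}\},\qquad 0\le k\le84\log A.$$
There are at most $Cn$ of them. Fix $k$ and consider
$$h=(h_1,h_2,h_3)=\Big(\frac u{\eta\tau},\ e^kP,\ e^kQ\Big).$$
We have $|h|\le5$ on $Y_k$ and $\|h\|_{r-1}\le CA^{85}$. Apply Lemma~\ref{Lem:YG} to $h/5$ with $s=r-1$. The set $Y_k$ is covered by the images of reparametrizations $\varphi$ with $\|h\circ\varphi\|_1\le5$. By \eqref{e.r}, their number is at most $CA^{170/(r-1)}\le Ce^{\varepsilon n}$.

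On $Y_k$ we have $h_3\ge1/e$, and $H_n\circ\sigma=(h_1,h_2/h_3)$ near $Y_k$. So $\|D(H_n\circ\sigma\circ\varphi)\|\le C$ at every point of $\varphi^{-1}(Y_k)$. Each $\varphi$ therefore contributes at most $C$ to the integral.
\end{proof}

\section{Proof of Theorems~\ref{Thm:area} and~\ref{Thm:half}}

\begin{proof}[Proof of Theorem~\ref{Thm:half}]
Let $n$ be large. We may assume that $\Fix(f^n)$ is finite. Theorem~\ref{Thm:cover} and Proposition~\ref{Pro:area} give
$$|H_n|_{E_n}\le Cn^3\exp\big(n(\htop(f)/2+5\varepsilon)\big).$$
By Proposition~\ref{Pro:index},
$$|1+d^n|\le\#\Fix(f^n)+\exp\big(n(\htop(f)/2+6\varepsilon)\big)$$
for large $n$. As $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:area}]
If $\htop(f)\le v(f)$, then $\htop(f)<2\log|d|$ and Theorem~\ref{Thm:half} applies.

Otherwise, the variational principle gives an ergodic measure $\mu$ with $h_\mu(f)>v(f)\ge\log|d|$. Let $\lambda_1\ge\lambda_2\ge-\infty$ be its Lyapunov exponents. Ruelle's inequality \cite{Rue78} gives $\lambda_1>0$, and Proposition~\ref{Pro:newhouse} gives $\lambda_2<0$. By Proposition~\ref{Pro:katok}, $p(f)\ge h_\mu(f)>\log|d|$.
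\end{proof}

\section{The proof of Theorem~\ref{Thm:cover}}\label{Sec:proof-cover}

We first iterate Lemma~\ref{Lem:step}.

\begin{Proposition}\label{Pro:iterate}
Let $\sigma$ be $1$-bounded and let $l\ge0$. Let $Y$ be one of the following sets:
\begin{enumerate}
\item[(a)] $\sigma^{-1}(B_l(x,\delta))$, where $x\in S$;
\item[(b)] $\{t:\ \|D_t(f^j\circ\sigma)\|\le8\ \text{ for all }0\le j\le l\}$.
\end{enumerate}
Then $\sigma(Y)$ is covered by the images of at most $Ce^{\varepsilon l}$ $l$-charts $\sigma'$ such that $\|f^j\circ\sigma'\|_1\le\delta/4$ for all $0\le j\le l$.
\end{Proposition}

\begin{proof}
For $0\le i\le l/q$, we construct a family $\Theta_i$ of at most $Ce^{\varepsilon qi}$ reparametrizations whose images cover $Y$. Each $\varphi\in\Theta_i$ will satisfy:
\begin{itemize}
\item $\|\varphi\|_1\le\delta/8$;
\item $\sigma\circ\varphi$ and $g^i\circ\sigma\circ\varphi$ are $\delta$-bounded;
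\item $\|g^j\circ\sigma\circ\varphi\|_1\le\delta$ for $0\le j\le i$.
\end{itemize}
A subdivision of the identity gives $\Theta_0$.

Let $\varphi\in\Theta_i$ and $i+1\le l/q$. In case (a), the map $g^{i+1}\circ\sigma\circ\varphi$ sends $\varphi^{-1}(Y)$ into the ball of radius $\delta$ about $g^{i+1}(x)$. In case (b), its derivative has norm at most $8\cdot\delta/8=\delta$ on $\varphi^{-1}(Y)$. In either case, apply Lemma~\ref{Lem:step} to the pair $\sigma\circ\varphi$ and $g^i\circ\sigma\circ\varphi$. It gives at most $e^{\varepsilon q}$ reparametrizations $\varphi'$, and the maps $\varphi\circ\varphi'$ form $\Theta_{i+1}$. The earlier bounds on first derivatives persist because $\|\varphi'\|_1\le1$.

Take $i=\lfloor l/q\rfloor$. The maps $f^j$ with $j<q$ have bounded $C^r$ norms. Hence $\|f^l\circ\sigma\circ\varphi\|_r\le C$, and $\|f^j\circ\sigma\circ\varphi\|_1\le C$ for all $j\le l$. One more subdivision completes the proof.
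\end{proof}

The sphere is covered by finitely many $1$-bounded maps. So case (a) shows that every ball $B_l(x,\delta)$ is covered by the images of $Ce^{\varepsilon l}$ $l$-charts.

Next we show that the derivative along an orbit starting in $E_n$ is controlled by two times that are at most $n/2$ apart.

\begin{Lemma}\label{Lem:two-times}
Let $n$ be large and $x\in E_n$. Then
\begin{equation}\label{e.shadow}
|f^{n+j}(x)-f^j(x)|\le\delta/4\qquad(0\le j\le n).
\end{equation}
Moreover, there are integers $0\le a\le n$ and $0\le m\le n/2$ such that $y=f^a(x)$ satisfies
\begin{equation}\label{e.two-times}
|D_yf^j(\xi)|\le4\big(|\xi|+|D_yf^m(\xi)|\big)\qquad(\xi\in T_yS,\ 0\le j\le2n-a).
\end{equation}
\end{Lemma}

\begin{proof}
By \eqref{e.En}, the left side of \eqref{e.shadow} is at most $2\Lambda\tau\eta$, which tends to $0$.

Write $M_j=D_xf^j:T_xS\to\RR^3$. For $0\le j\le n$ and $\xi\in T_xS$, \eqref{e.En} gives
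$$|\xi|/2\le|M_n\xi|\le\Lambda|M_j\xi|.$$
In particular $M_j$ is injective. We also have $M_{n+j}=D_{f^n(x)}f^j\circ M_n$. Using \eqref{e.En} and the bounds on the first two derivatives of the extension of $f^j$, we get
$$|M_{n+j}\xi-M_j\xi|\le2\Lambda\eta|\xi|\le4\Lambda^2\eta|M_j\xi|=4\Lambda^{-1}|M_j\xi|.$$
Thus, for large $n$,
\begin{equation}\label{e.periodic}
\tfrac12|M_j\xi|\le|M_{n+j}\xi|\le2|M_j\xi|\qquad(0\le j\le n).
\end{equation}

We now argue as in Auerbach's lemma. Consider the linear forms $\xi\mapsto\langle M_j\xi,e\rangle$, where $0\le j\le n$ and $e\in\RR^3$ is a unit vector. They form a compact set that spans $T_x^*S$. Choose two of them, $\ell_1$ and $\ell_2$, that maximize $|\ell_1\wedge\ell_2|$, and let $j_1\le j_2$ be their times. By Cramer's rule, every form of the set equals $\alpha_1\ell_1+\alpha_2\ell_2$ with $|\alpha_1|,|\alpha_2|\le1$. Therefore
$$|M_j\xi|\le|M_{j_1}\xi|+|M_{j_2}\xi|\qquad(0\le j\le n).$$

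If $j_2-j_1\le n/2$, put $a=j_1$ and $m=j_2-j_1$. Otherwise put $a=j_2$ and $m=n+j_1-j_2$. In both cases, \eqref{e.periodic} gives
$$|M_j\xi|\le4\big(|M_a\xi|+|M_{a+m}\xi|\big)\qquad(0\le j\le2n).$$
Since $M_a$ is an isomorphism onto $T_yS$, this proves \eqref{e.two-times}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:cover}]
Call $(a,m)$ a \emph{type} of $x\in E_n$ if \eqref{e.two-times} holds. There are at most $(n+1)^2$ types. Fix one, and let $E'$ be the set of points of $E_n$ having this type.

\emph{The first $m$ iterates.} By the definition of topological entropy, $S$ is covered by $Ce^{m(\htop(f)+\varepsilon)}$ balls $B_m(\cdot,\delta)$. By case (a) of Proposition~\ref{Pro:iterate}, and since $m\le n/2$, it is covered by the images of at most
$$C\exp\big(n(\htop(f)/2+\varepsilon)\big)$$
$m$-charts.

\emph{The remaining iterates.} Let $\sigma$ be one of these $m$-charts, and suppose that $\sigma(t)\in f^a(E')$. Both $D_t\sigma$ and $D_t(f^m\circ\sigma)$ have norm at most $1$. So \eqref{e.two-times} gives
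$$\|D_t(f^j\circ\sigma)\|\le8\qquad(0\le j\le2n-a).$$
Apply case (b) of Proposition~\ref{Pro:iterate} with $l=2n-a$. The set $f^a(E')\cap\sigma_*$ is covered by $Ce^{2\varepsilon n}$ sets $U$ such that $f^j(U)$ has diameter at most $\delta/2$ for all $0\le j\le2n-a$.

\emph{Return to time zero.} Let $x,x'\in E'$ be such that $f^a(x)$ and $f^a(x')$ lie in the same set $U$. Since $a\le n$, we have $|f^{n+j}(x)-f^{n+j}(x')|\le\delta/2$ for $0\le j\le n$. By \eqref{e.shadow}, $x'\in B_n(x,\delta)$.

Summing over types, we find that $E_n$ is covered by $Cn^2\exp\big(n(\htop(f)/2+3\varepsilon)\big)$ balls $B_n(\cdot,\delta)$. By case (a) again, each of them is covered by $Ce^{\varepsilon n}$ $n$-charts.
\end{proof}

\appendix

\section{Entropy above the growth of area}

The two propositions below are known in substance. We include the arguments because $f$ has critical points. Let $\mu$ be an ergodic measure of a smooth map $f:S\to S$, with exponents $\lambda_1\ge\lambda_2\ge-\infty$.

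The first is a case of Newhouse's comparison of entropy with volume growth \cite{New88}.

\begin{Proposition}\label{Pro:newhouse}
If $\lambda_2\ge0$, then $h_\mu(f)\le v(f)$.
\end{Proposition}

\begin{proof}
Since $\int\log|\Jac f|\,d\mu=\lambda_1+\lambda_2$ is finite, the functions $\phi_q=\log\|(Df^q)^{-1}\|$ are integrable. Moreover $\frac1q\int\phi_q\,d\mu\to-\lambda_2\le0$. Given $\varepsilon>0$, choose $q$ and an ergodic component $\nu$ of $\mu$ for $g=f^q$ such that $\int\phi_q\,d\nu<\gamma:=q\varepsilon$. Then $h_\nu(g)=qh_\mu(f)$. By the theorems of Birkhoff and Egorov, there is a set $K$ with $\nu(K)>1/2$ such that, for large $n$,
$$\sum_{i\le l<j}\phi_q(g^l(x))\le2\gamma n\qquad(x\in K,\ 0\le i\le j\le n).$$

The inverse function theorem gives $c>0$ with the following property. If $b=\|(D_zg)^{-1}\|$ is finite, then $g$ has an inverse branch sending $g(z)$ to $z$. It is defined on the geodesic ball of radius $c\max\{b,1\}^{-2}$ and has Lipschitz constant at most $e^\gamma b$.

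For $x\in K$, pull back the ball of radius $e^{-8\gamma n}$ about $g^n(x)$ along the orbit of $x$. The successive pullbacks have radius at most $e^{-5\gamma n}$. For large $n$ this is less than $ce^{-4\gamma n}$, so all the branches are defined. We obtain a set $U_x$ that $g^n$ maps diffeomorphically onto the ball, and whose first $n$ iterates stay within $e^{-5\gamma n}$ of those of $x$.

By Katok's entropy formula \cite{Kat80}, there is $\delta'>0$ such that, for large $n$, the set $K$ contains $e^{n(h_\nu(g)-\gamma)}$ points that are $(n,\delta')$-separated for $g$. The corresponding sets $U_x$ are disjoint. Hence $\int|\Jac g^n|\ge e^{n(h_\nu(g)-17\gamma)}$, and so $v(f)\ge h_\mu(f)-17\varepsilon$.
\end{proof}

For the second, we use the following extension of Katok's horseshoe theorem, due to Lian and Young \cite{LiY11}. Let $F$ be an injective $C^2$ map of a separable Hilbert space whose derivative is everywhere injective and compact. Let $\hat\mu$ be an ergodic measure on a compact set $\mathcal A=F(\mathcal A)$, with positive entropy and no zero Lyapunov exponent. Then for every $\varepsilon>0$ there are $k,N\ge1$ with $\log N>k(h_{\hat\mu}(F)-\varepsilon)$ such that $F^k$ has an invariant set on which it is conjugate to the full shift on $N$ symbols. In particular $p(F)\ge h_{\hat\mu}(F)$.

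\begin{Proposition}\label{Pro:katok}
If $h_\mu(f)>0$ and $\lambda_1,\lambda_2\neq0$, then $p(f)\ge h_\mu(f)$.
\end{Proposition}

\begin{proof}
Choose a smooth nondecreasing function $\chi:[0,\infty)\to[0,1]$ that equals $0$ near $0$, equals $1$ near $1$, and has exactly three fixed points. Define $\bar f(x)=\chi(|x|)f(x/|x|)$ on $\RR^3$. Then $\#\Fix(\bar f^n)=2\#\Fix(f^n)+1$. On the space of square-summable sequences in $\RR^3$, put
$$F(x_0,x_1,x_2,\dots)=\big(\bar f(x_0),\ x_0,\ x_1/2,\ x_2/3,\ \dots\big).$$
This map is smooth and injective, and its derivative is injective and compact. The set
$$\mathcal A=\big\{(z_0,\ z_{-1}/1!,\ z_{-2}/2!,\ \dots):\ z_{-i}\in S,\ f(z_{-i-1})=z_{-i}\big\}$$
is compact, and $F|_{\mathcal A}$ is the natural extension of $f$. So $\mu$ lifts to an ergodic measure $\hat\mu$ with the same entropy.

The derivative $DF$ preserves the subspace $\{x_0=0\}$ and acts on it as a weighted shift of spectral radius zero. On the quotient it acts as $D\bar f$, which vanishes on radial vectors at points of $S$. Hence the finite exponents of $\hat\mu$ are among $\lambda_1$ and $\lambda_2$, and $p(F)\ge h_\mu(f)$.

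Finally, a fixed point of $F^n$ is determined by its first coordinate, which is a fixed point of $\bar f^n$. Thus $p(F)\le p(f)$.
\end{proof}

\end{document}
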